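\documentclass{article}
\usepackage{amsmath,amssymb}

\title{Higher centres and the converse to the generalised Deligne conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{\bf Theorem}[section]
\newtheorem{defin}{\bf Definition}[section]
\newtheorem{pro}{\bf Proposition}[section]
\newtheorem{lem}{\bf Lemma}[section]
\newtheorem{cor}{\bf Corollary}[section]
\numberwithin{equation}{section}

\newcommand{\Proof}{\noindent{\bf Proof. \ }}
\newcommand{\Remark}{\noindent{\bf Remark. \ }}
\newcommand{\Example}{\noindent{\bf Example. \ }}
\newcommand{\Qed}{\hfill$\scriptstyle\clubsuit$\par\medskip}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\V}{\mathcal{V}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\Cen}{\mathfrak{Z}}
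\newcommand{\pp}{\mathfrak{p}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\B}{\mathrm{B}}
\newcommand{\Pois}{\mathsf{Pois}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Nat}{Nat}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator*{\colim}{colim}

\begin{document}
\maketitle

\begin{abstract}
The generalised Deligne conjecture, which is now a theorem, says that the centre of an $E_k$-algebra is an $E_{k+1}$-algebra. We ask whether every $E_{k+1}$-algebra is a centre.

For iterated loop spaces of finite type the answer is yes for all $k$. This follows from a realisation theorem: every connected space with finite fundamental group and finitely generated homotopy groups is equivalent to $\B\!\Aut(X)$ for a simply connected space $X$ of finite type. No primes are inverted, and $X$ can be as highly connected as we wish.

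Without inverses the answer is no. For every $k\ge 3$ there is an $E_{k+1}$-space which is not a centre. For every $k\ge2$ and every field of characteristic zero there is a finite-dimensional $E_{k+1}$-algebra which is not the Hochschild complex of any $E_k$-algebra. Both obstructions come from symmetries of the little discs operad.
\end{abstract}

\tableofcontents

\section{Does every symmetry come from a centre?}

The centre of a monoid is commutative, and every commutative monoid is a centre, namely its own. The first half of this remark is an instance of the Eckmann-Hilton argument, and it survives in higher dimensions. The Drinfeld centre of a monoidal category is braided, and Baez and Dolan proposed that the centre of a $k$-tuply monoidal $n$-category is always $(k+1)$-tuply monoidal \cite{BD}. The linear version is the Deligne conjecture. In Kontsevich's generalised form \cite{K}, it asserts that the Hochschild complex of an algebra over the little $k$-discs operad $E_k$ is an $E_{k+1}$-algebra. These problems are among the motivations for Batanin's study of the Eckmann-Hilton argument through higher operads \cite{Bat}. They have been solved: see, for example, \cite{MS} for $k=1$, \cite{HKV} for all $k$, and \cite{HA} for a proof which works in any presentably symmetric monoidal $\infty$-category.

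The second half of the remark has no such obvious extension. An $E_{k+1}$-algebra, regarded as an $E_k$-algebra, is usually much smaller than its centre. So does a centre have any property beyond those predicted by the Eckmann-Hilton argument, or is every $E_{k+1}$-algebra a centre? We show that the answer depends on the existence of inverses.

\begin{itemize}
\item For every $k\ge1$, every grouplike $E_{k+1}$-space with finitely generated homotopy groups is the centre of a grouplike $E_k$-space (Theorem \ref{loops}).
\item For every $k\ge3$ there is an $E_{k+1}$-space which is not the centre of any $E_k$-space (Theorem \ref{monoid}).
\item For every $k\ge2$ and every field of characteristic zero there is a finite-dimensional $E_{k+1}$-algebra which is not the Hochschild complex of any $E_k$-algebra (Theorem \ref{linear}). So the converse to the generalised Deligne conjecture fails in all dimensions greater than one.
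\end{itemize}

The centre of $\Omega^kX$, for a $(k-1)$-connected space $X$, is $\Omega^{k+1}\B\!\Aut(X)$, where $\Aut(X)$ is the space of self-equivalences of $X$. The first statement is therefore a realisation problem for classifying spaces, and we prove more than it requires. {\it Every connected space $Y$ with finite fundamental group and finitely generated homotopy groups is equivalent to $\B\!\Aut(X)$ for a simply connected space $X$ of finite type. Moreover, $X$ can agree with any given simply connected finite complex in any given range of dimensions} (Theorem \ref{main}).

Two parts of this problem have a long history. Schlessinger asked which simply connected spaces occur, up to rational equivalence, as the universal cover of $\B\!\Aut(X)$ \cite[p.~519]{FHT}. Lupton and Smith \cite{LS} realised several families. They also showed that $S^4$ and $\mathbb{C}P^2$ cannot be realised by a simply connected rational $X$ with finite-dimensional homotopy. Further restrictions of this kind are in \cite{BLZ}. Kahn asked which groups occur as $\pi_0\Aut(X)$. Costoya and Viruel realised all finite groups \cite{CV}, and infinite groups are treated in \cite{Ben,BYL}. These works control either the rational homotopy type of the identity component of $\Aut(X)$ or the group of components. For centres of $k$-fold loop spaces we have to control the integral homotopy type, and at the same time keep $X$ highly connected.

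As in \cite{CV}, our starting point is the method of Frucht: one removes the symmetries of an object by attaching distinguishable labels to it. Our labels are infinite products of Eilenberg-Mac Lane spaces, attached in the manner of the spaces of Davis and Januszkiewicz \cite{DJ}. We study self-maps one piece of a homotopy colimit at a time, as Jackowski, McClure and Oliver did for classifying spaces of Lie groups \cite{JMO}. The pieces are recovered by inverting cohomology classes, an idea from the Smith theory of Dwyer and Wilkerson \cite{DW}. The decisive point is that a label has infinitely many polynomial classes, so that inverting them loses no information. Mandell's theorems on cochains \cite{Man1,Man2} turn this observation into an integral statement about spaces.

The counterexamples have a common source. A symmetry of the operad $E_k$ moves an algebra and its centre simultaneously, but a sufficiently high homotopy of automorphisms of the algebra acts on the centre through an element of the centre. Hence a centre with few elements can hardly be moved at all. For spaces we apply this to rotations of discs, and for complexes to rescaling of the Poisson bracket. We do not obtain a description of all centres in these two cases. The obstruction says nothing about spaces for $k\le2$, or about complexes for $k=1$.

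The paper is arranged as follows.

In Section \ref{general} we recall the definition of the centre, compute it for loop spaces and derive the general obstruction. The reader interested only in classifying spaces can begin with Section \ref{lifts}, where we prove the unique lifting property of labels.

In Section \ref{orbits} we write $\Omega Y$ as the space of endomorphisms of a diagram of truncated spaces. Section \ref{labels} describes how to label such a diagram. In Section \ref{iteration} we iterate this construction and show that every self-equivalence of the resulting space respects the labels. Section \ref{realisation} contains the realisation theorems.

Sections \ref{rotations} and \ref{rescaling} contain the counterexamples. The first of them uses the realisation theorem, and the second depends only on Section \ref{general}.

\medskip

\noindent{\bf Conventions.} We work in the $\infty$-category of spaces, so limits, colimits, fibres and Kan extensions are the homotopy ones. A space is of {\it finite type} if its integral homology is finitely generated in each degree. It is {\it simple} if, in each component, the fundamental group acts trivially on all homotopy groups. A map is {\it $d$-connected} if its fibres are $(d-1)$-connected. A colimit of $d$-connected maps is $d$-connected. A {\it down-set} in a poset is a downward closed subset. The colimit of a diagram over a union of two down-sets is the pushout of the two colimits along the colimit over the intersection, and we write such a pushout as a union.

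\section{General realisation problem}\label{general}

Let $\V$ be a presentably symmetric monoidal $\infty$-category and let $k\ge1$. We write $\A_k(\V)$ for the symmetric monoidal $\infty$-category of $E_k$-algebras in $\V$, and $\M_k(\V)$ for its space of objects. Thus $\pi_{j+1}(\M_k(\V),A)=\pi_j\Aut(A)$. We write $A^\times$ for the space of invertible elements in $\Map(1,A)$. By Dunn additivity \cite[5.1.2.2]{HA}, an $E_{k+1}$-algebra is the same as an associative algebra in $\A_k(\V)$.

\begin{defin}
The centre $\Cen(A)$ of an $E_k$-algebra $A$ is the final associative algebra in $\A_k(\V)$ equipped with an action on $A$.
\end{defin}

The centre exists, and its underlying $E_k$-algebra represents the functor $N\mapsto\Map_{A/}(N\otimes A,A)$. If $\V=\Mod_R$, its underlying module is the Hochschild complex, that is, the complex of endomorphisms of $A$ as an $E_k$-module over itself \cite[Section 5.3.1]{HA}.

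To compare this with the definition of Baez and Dolan we use the following results of Gepner and Haugseng \cite[Sections 5.7 and 6.3]{GH}. Complete $\V$-enriched $k$-categories form a presentably symmetric monoidal $\infty$-category. There is a fully faithful symmetric monoidal functor $\B^k$ from $\A_k(\V)$ to pointed $\V$-enriched $k$-categories. Its right adjoint $\Omega^k$ takes $k$-fold endomorphisms of the base object. By completeness, $(\Omega^k\C)^\times$ is the $k$-fold loop space of the space of objects of $\C$.

\begin{pro}\label{BDcentre}
Let $\C=\B^kA$, and let the internal hom $\Fun(\C,\C)$ be pointed by the identity. Then $\Cen(A)\simeq\Omega^k\Fun(\C,\C)$ as $E_{k+1}$-algebras, naturally with respect to equivalences of $A$.
\end{pro}

\Proof The functor $\Omega^k$ is lax monoidal. So the action of $\Fun(\C,\C)$ on $\C$ gives an action of the associative algebra $\Omega^k\Fun(\C,\C)$ on $\Omega^k\C=A$. It is universal because
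$$\Map(N,\Omega^k\Fun(\C,\C))\simeq\Map_{\C/}(\B^kN\otimes\C,\C)\simeq\Map_{A/}(N\otimes A,A).$$
The second equivalence uses that a functor under $\C$ is automatically pointed. \Qed

\Example If $X$ is a pointed $(k-1)$-connected space and $A=\Omega^kX$, then $\C$ is the $\infty$-groupoid $X$. Hence
\begin{equation}\label{loopcentre}
\Cen(\Omega^kX)\simeq\Omega^k_{\rm id}\Map(X,X)\simeq\Omega^{k+1}\B\!\Aut(X).
\end{equation}

The definition of the centre uses only the monoidal structure of $\A_k(\V)$. Therefore a symmetric monoidal self-equivalence $\sigma$ of $\A_k(\V)$ induces a self-equivalence of $\A_{k+1}(\V)$, and $\Cen(\sigma A)\simeq\sigma\Cen(A)$ naturally in $\sigma$. This gives our obstruction.

\begin{pro}\label{obstruction}
Let $\Gamma$ be a pointed space with a pointed map to the space of symmetric monoidal self-equivalences of $\A_k(\V)$. Let $B=\Cen(A)$ and $j\ge k+1$. Suppose that $\pi_{j-k-1}B^\times\to\pi_{j-k-1}A^\times$ is injective. Then the orbit map
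$$\Gamma\longrightarrow\M_{k+1}(\V),\qquad\sigma\mapsto\sigma B,$$
is zero on $\pi_j$.
\end{pro}

\Proof The orbit map of $B$ is the orbit map of $A$ followed by $\Cen$. So it is enough to show that $\pi_{j-1}\Aut(A)\to\pi_{j-1}\Aut(B)$ is zero. The formula in Proposition \ref{BDcentre} does not involve the base object of $\C$. Hence this homomorphism factors through the unpointed automorphisms of $\C$, that is, through
$$\pi_{j-1}\Aut(\C)=\pi_{j-k-1}B^\times.$$
The map $B\to A$ is evaluation at the base object, and the automorphisms of $A$ fix this object. So the image of $\pi_{j-1}\Aut(A)$ lies in the kernel of $\pi_{j-k-1}B^\times\to\pi_{j-k-1}A^\times$, which is trivial. \Qed

\section{Cochains and unique lifts}\label{lifts}

For a space $U$ of finite type and a commutative ring $\Lambda$, put
$$U(\Lambda)=\Map_{E_\infty}(C^*(U;\ZZ),\Lambda).$$
Then $\Map(S,U(\Lambda))$ is the space of $E_\infty$-maps $C^*(U;\ZZ)\to C^*(S;\Lambda)$. If $\Lambda$ contains a field $\FF$, it is also the space of $\FF$-linear $E_\infty$-maps $C^*(U;\FF)\to C^*(S;\Lambda)$.

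Let $\hat\QQ=\hat\ZZ\otimes\QQ$, and suppose that $U$ is connected and nilpotent. We use the following results of Sullivan and Mandell. The map $U\to U(\bar\FF_p)$ is $p$-completion \cite{Man1}, and $U\to U(\QQ)$ is rationalisation. The space $U(\ZZ_p)$ is local for mod $p$ homology, so $U\to U(\ZZ_p)$ extends canonically over the $p$-completion. The resulting map
$$\textstyle\prod_pU(\bar\FF_p)\longrightarrow U(\hat\ZZ)\longrightarrow U(\hat\QQ)$$
is also a rationalisation \cite[Section 1]{Man2}. So the arithmetic square gives a natural equivalence
\begin{equation}\label{square}
U\ \simeq\ \Bigl(\textstyle\prod_pU(\bar\FF_p)\Bigr)\times_{U(\hat\QQ)}U(\QQ).
\end{equation}

This remains true if $U$ has finitely many components, all nilpotent. Indeed, a point of $\prod_pU(\bar\FF_p)$ selects a component of $U$ for each prime, and a point of $U(\QQ)$ selects one component. The two points induce the same homomorphism $H^0(U;\ZZ)\to\hat\QQ$ only if all these components coincide. So the pullback is the disjoint union of the pullbacks for the components.

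For $n\ge1$ define the {\it label}
$$K(n)=\prod_{m\ge n}K(\ZZ,2m).$$
It is a $(2n-1)$-connected loop space of finite type. Denote its fundamental classes by $e_m$, $m\ge n$. By the computations of Cartan and Serre, $H^*(K(n);\FF)$ is a free module over the polynomial ring $\FF[e_n,e_{n+1},\ldots]$ for every field $\FF$.

\begin{lem}\label{lifting}
Let $U\to W$ be a map of simple spaces of finite type, and let $f:K(n)\to W$ be a map. Suppose that for every prime field $\FF$ there are classes $x_m\in H^{2m}(W;\FF)$, $m\ge n$, such that
\begin{itemize}
\item[(a)] some power of $x_m$ annihilates $H^*(W,U;\FF)$;
\item[(b)] $f^*x_m-e_m$ is nilpotent.
\end{itemize}
Then the space of lifts of $f$ to $U$ is contractible.
\end{lem}

\Proof By (\ref{square}) it suffices to show that the space of lifts of $K(n)\to W(\Lambda)$ to $U(\Lambda)$ is contractible for $\Lambda=\bar\FF_p$, $\QQ$ and $\hat\QQ$. Let $\FF$ be the prime field of $\Lambda$ and put
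$$A=C^*(W;\FF),\qquad A'=C^*(U;\FF),\qquad D=C^*(K(n);\Lambda).$$
Then $D$ is an $A$-algebra through $f$, and the space in question is $\Map_A(A',D)$.

For a nonempty finite set $I$ of indices, let $D_I$ be the $E_\infty$-algebra obtained from $D$ by inverting $e_m$ for $m\in I$. By (b), the corresponding classes $x_m$ become invertible in $D_I$. By (a), the map $A\to A'$ becomes an equivalence after inverting any one of them. Hence $\Map_A(A',D_I)$ is contractible. It remains to prove that $D\simeq\lim_ID_I$.

Let $\Gamma_r$ be the fibre of the map from $D$ to the limit over the nonempty subsets $I\subset\{n,\ldots,n+r-1\}$. Then $\Gamma_0=D$, and there are fibre sequences
$$\Gamma_{r+1}\longrightarrow\Gamma_r\longrightarrow\Gamma_r[e_{n+r}^{-1}].$$
Suppose that $H^*\Gamma_r$ is free over $\FF[e_m:m\ge n+r]$, as it is for $r=0$. Then the second map is injective on cohomology. So the first map is zero on cohomology, and $H^*\Gamma_{r+1}$ is free over the remaining variables. By induction all the transition maps are zero on cohomology. Therefore $\lim_r\Gamma_r=0$, as required. \Qed

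\section{Diagrams of orbits}\label{orbits}

From now until the end of Section \ref{realisation} we fix a connected space $Y$ with finite fundamental group and finitely generated homotopy groups, and put $G=\Omega Y$. For $\ell\ge-1$ let $G_\ell=\tau_{\le\ell}G$ be the Postnikov truncation, so that $G_{-1}$ is a point. It is a loop space of finite type on which $G$ acts by translations. An {\it orbit} is a $G$-space equivalent to some $G_\ell$.

\begin{defin}
A presentation of $G$ consists of a countable poset $P$, in which every set $P_{\le p}$ is finite, and a diagram $T$ of orbits indexed by $P$, with the following properties.
\begin{itemize}
\item[(P1)] The action map $G\to\Nat(T,T)$ is an equivalence. Here $\Nat$ means natural transformations of the underlying diagrams of spaces.
\item[(P2)] The colimit $|T|$ is simply connected and of finite type.
\item[(P3)] Every map $T_p\to|T|$ is null-homotopic.
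\end{itemize}
\end{defin}

\begin{pro}\label{start}
For every simply connected finite complex $Z$ there is a presentation of $G$ with $|T|\simeq Z$.
\end{pro}

\Proof Represent $Y$ by a countable simplicial complex, with face poset $\Sigma$. Let $\Sigma'\supset\Sigma$ be the face poset of the wedge of the cone on $Y$ with a triangulation of $Z$. The functor which sends $y\in Y$ to the $G$-space of paths from the base point to $y$ restricts to a diagram $\Pi$ on $\Sigma$. Since $Y$ is the localisation of $\Sigma$ at all arrows, the Yoneda lemma gives $\Nat(\Pi,\Pi)\simeq G$.

Let $J$ be the zigzag poset
$$a_{-1}>b_0<a_0>b_1<a_1>b_2<\cdots,$$
and put $\ell(a_i)=\ell(b_i)=i$. The function $\ell$ reverses the order. Define
$$P=\{(\sigma,z)\in\Sigma'\times J\ :\ \sigma\in\Sigma\ \mbox{ or }\ z=a_{-1}\}.$$
On the down-set $P^\circ=\Sigma\times(J\setminus\{a_{-1}\})$ put $T(\sigma,z)=\tau_{\le\ell(z)}\Pi_\sigma$. On its complement let $T$ be a point. Then $T$ is the right Kan extension of its restriction to $P^\circ$. Using this, the universal property of truncation and the convergence of Postnikov towers, we get
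$$\Nat_P(T,T)\simeq\Nat_{P^\circ}(T,T)\simeq\Nat_{P^\circ}(\Pi,T)\simeq\Nat_\Sigma\bigl(\Pi,\lim_z\tau_{\le\ell(z)}\Pi\bigr)\simeq G.$$
This proves (P1).

The projection $P\to J$ is an opfibration, so we can compute $|T|$ by taking the colimits over its fibres first. With $Y_i=\colim_\Sigma\tau_{\le i}\Pi$, we obtain the zigzag
$$Z\longleftarrow Y_0\stackrel{\simeq}{\longrightarrow}Y_0\longleftarrow Y_1\stackrel{\simeq}{\longrightarrow}Y_1\longleftarrow\cdots,$$
whose colimit is $Z$. The map $Y_0\to Z$ factors through the cone on $Y$, which gives (P3). \Qed

\section{Labelled diagrams}\label{labels}

Let $(P,T)$ be a presentation and put $Z=|T|$. We are going to construct a new presentation $(P',T')$.

First we adjoin a new minimal element $p^-$ for each $p\in P$, and declare that $p^-<q$ if and only if $q\in P$ and $p\le q$. Call the resulting poset $P^+$. The map $\rho:P^+\to P$ with $\rho(p^-)=\rho(p)=p$ is left adjoint to the inclusion. Hence replacing $T$ by $T\rho$ changes neither the colimit nor the space of endomorphisms. We write $T_a$ for $T_{\rho(a)}$.

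Next we choose a {\it degree function}. This is an injective order preserving function $n:P^+\to\{2,3,\ldots\}$ such that $T_a$ is $n(a)$-truncated for all $a$. Its values can be taken in any given infinite set of positive integers, because $P^+$ can be enumerated so that each element comes after all the smaller ones. Put
$$K_a=K(n(a)),\qquad K_{\ge a}=\prod_{b\ge a}K_b.$$
The space $K_{\ge a}$ is $(2n(a)-1)$-connected and of finite type.

Represent $K_b$ by a countable simplicial complex. Let $Q_b$ be its face poset, and let $*\in Q_b$ be a vertex, so that $*$ is a minimal element. Let $Q_{\ge a}$ be the poset of families $x=(x_b)_{b\in P^+}$, $x_b\in Q_b$, such that the set $\{b:x_b\ne*\}$ is finite and contained in $P^+_{\ge a}$. Its classifying space is $K_{\ge a}$. Now define
$$P'=\{(a,x):a\in P^+,\ x\in Q_{\ge a}\},\qquad T'(a,x)=T_a,\qquad Z'=|T'|,$$
where $P'$ has the product order. The poset $P'$ is countable, and every element has finitely many elements below it. The projection $\pi:P'\to P^+$ is a Grothendieck fibration with fibres $Q_{\ge a}$.

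We need two families of subspaces of $Z'$.

For a down-set $D\subset P^+$, let $U_D$ be the colimit of $T'$ over $\pi^{-1}D$. Suppose that $a\notin D$ and that $D\cup\{a\}$ is again a down-set. Then $\pi^{-1}(D\cup\{a\})$ is the union of the down-sets $\pi^{-1}D$ and $P^+_{\le a}\times Q_{\ge a}$. So, with $L_a=\colim_{b<a}T_b$,
\begin{equation}\label{cell}
U_{D\cup\{a\}}\ =\ U_D\ \cup_{L_a\times K_{\ge a}}\ (T_a\times K_{\ge a}).
\end{equation}
For $q\in P$ we write $U_q$ for $U_D$ with $D=P^+_{\le q}$.

For any subset $S\subset P^+$, let $Z^S$ be the colimit of $T'$ over the down-set of pairs $(a,x)$ with $x_b=*$ for all $b\notin S$. Setting these coordinates equal to $*$ gives a retraction $Z'\to Z^S$. We have $Z^\emptyset=Z$, and in this case we denote the inclusion and the retraction by
$$\iota:Z\to Z',\qquad r:Z'\to Z.$$
They are $G$-equivariant. If $S^c$ is the complement of $S$ and $D$ is a down-set containing $S$, then
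\begin{equation}\label{cover}
Z'=Z^{S^c}\cup U_D,\qquad Z^S=Z\cup(Z^S\cap U_D).
\end{equation}

\begin{lem}\label{new}
The pair $(P',T')$ is a presentation. The retraction $Z'\to Z^S$ is $d$-connected if $2n(b)\ge d$ for all $b\notin S$. The spaces $U_q$ are simple and of finite type, and $\pi_0U_q=\pi_0T_q$.
\end{lem}

\Proof The connectivity statement follows by induction from (\ref{cell}) and its analogue for $Z^S$. In particular $Z'$ is simply connected. If $S$ is finite, we can take $D$ finite in (\ref{cover}). Then $Z^S$ is a finite colimit of spaces of finite type. Only finitely many labels have degree below a given bound, so $Z'$ is of finite type. This proves (P2).

The map $T'(a,x)\to Z'$ is homotopic to $T_a\to Z\to Z'$, since $K_{\ge a}$ is connected. This gives (P3). Right Kan extension along the fibration $\pi$ is computed on fibres. So the value of $\pi_*T'$ at $a$ is $\Map(K_{\ge a},T_a)$, which is $T_a$ by the choice of $n$. Hence $\Nat(T',T')\simeq\Nat(T\rho,T\rho)\simeq G$, and (P1) holds.

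The space $U_q$ is of finite type by (\ref{cell}). The argument used for $Z'$ shows that the retraction $U_q\to T_q$ is $4$-connected. Thus it is bijective on $\pi_0$ and $\pi_1$, and every orbit map $G\to U_q$ is surjective on $\pi_1$. A loop in $G$ gives a homotopy from the identity of $U_q$ to itself, so the corresponding loop in $U_q$ acts trivially on homotopy groups. Hence $U_q$ is simple. \Qed

\begin{lem}\label{nil}
Let $D\subset P^+$ be a down-set and let $\FF$ be a field. Suppose that a homogeneous class $x\in H^*(Z';\FF)$ has nilpotent restrictions to $Z$ and to $T_a\times K_{\ge a}$ for every $a\notin D$. Then some power of $x$ annihilates $H^*(Z',U_D;\FF)$.
\end{lem}

\Proof Passing to a power, we may assume that $x$ vanishes on $Z$. By Lemma \ref{new}, $x$ is pulled back along the retraction $Z'\to Z^S$ for some finite set $S$. This retraction carries $Z^{S^c}$ into $Z$, so $x$ vanishes on $Z^{S^c}$. Let $D'$ be the down-set generated by $D$ and $S$. By (\ref{cover}) and excision, $x$ annihilates $H^*(Z',U_{D'})$.

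The set $D'\setminus D$ is finite. By (\ref{cell}), $H^*(U_{D'},U_D)$ is built by finitely many long exact sequences from modules over the rings $H^*(T_a\times K_{\ge a})$ with $a\notin D$. So it is annihilated by a power of $x$, and the lemma follows. \Qed

For $q\in P$ and $t\in T_q$, let $j_{q,t}$ be the map
$$K_q=\{t\}\times K_q\ \subset\ T_q\times K_{\ge q}\ \longrightarrow\ Z'.$$
Let $e_{q,m}\in H^{2m}(Z')$ be the pullback of $e_m$ along the projection $Z'\to K_q$ given by the coordinate $x_q$. Then $j_{q,t}^*e_{q,m}=e_m$.

\begin{defin}
A self-map $\phi$ of $Z'$ is good if, for all $q\in P$ and $t\in T_q$, the space of lifts of $\phi j_{q,t}$ to $U_q$ is contractible.
\end{defin}

The good maps form a union of components $\mathcal{G}\subset\Map(Z',Z')$. The next proposition shows that a good map can move $Z$ only by an element of $G$.

\begin{pro}\label{rigid}
The action of $G$ on $Z'$ takes values in $\mathcal{G}$. There is a map $c:\mathcal{G}\to G$ such that
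\begin{itemize}
\item[(i)] the composite $G\to\mathcal{G}\to G$ is homotopic to the identity;
\item[(ii)] the composite $\mathcal{G}\to G\to\Map(Z,Z)$ is homotopic to $\phi\mapsto r\phi\iota$.
\end{itemize}
\end{pro}

\Proof The class $e_{q,m}$ vanishes on $Z^{\{q\}^c}$, so it annihilates $H^*(Z',U_q)$ by (\ref{cover}). For $g\in G$ we have $gj_{q,t}\simeq j_{q,gt}$. Hence $g$ is good by Lemma \ref{lifting}.

The diagram $U:q\mapsto U_q$ on $P$ is the left Kan extension of $T'$ along $\rho\pi$, so its colimit is $Z'$. Consider the map
\begin{equation}\label{natmap}
\Nat(U,U)\longrightarrow\Nat(U,Z')=\Map(Z',Z'),
\end{equation}
where $Z'$ also denotes the constant diagram. Its fibre over $\phi$ is the end, over all pairs $p\le q$ in $P$, of the spaces of lifts to $U_q$ of the maps
$$U_p\longrightarrow Z'\stackrel{\phi}{\longrightarrow}Z'.$$

Fix $p\le q$. Every $a\le p$ satisfies $a\le q$. So the poset $\pi^{-1}(P^+_{\le p})$ has $Q_q$ as a direct factor, and $U_p\simeq K_q\times V$ for some space $V$. Since $\pi_0V=\pi_0T_p$, every slice $K_q\times\{v\}\to Z'$ is homotopic to one of the maps $j_{q,t}$. The space of lifts on $U_p$ is the limit over $v\in V$ of the spaces of lifts on the slices. If $\phi$ is good, it is therefore contractible. We conclude that (\ref{natmap}) is an equivalence over $\mathcal{G}$. Let $\lambda:\mathcal{G}\to\Nat(U,U)$ be its inverse there.

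The section $p\mapsto(p,*)$ of $\rho\pi$ gives equivariant transformations $i:T\to U$ and $\epsilon:U\to T$ with $\epsilon i={\rm id}$. On colimits they induce $\iota$ and $r$. Put
$$c(\phi)=\epsilon\,\lambda(\phi)\,i\ \in\ \Nat(T,T)\simeq G.$$
Passing to colimits gives (ii). The action of $G$ on $U$ lifts its action on $Z'$ through (\ref{natmap}), so it agrees with the restriction of $\lambda$ to $G$. Equivariance of $i$ and $\epsilon$ now gives (i). \Qed

\section{Cohomology of the iterated construction}\label{iteration}

Fix a simply connected finite complex $Z$ and an integer $N\ge2$. Let $(P_0,T_0)$ be the presentation of Proposition \ref{start}, and put $(P_{s+1},T_{s+1})=(P_s',T_s')$. Choose the degree functions so that their images are pairwise disjoint and the one used at step $s$ has values at least $N+s$. Define
$$X_s=|T_s|,\qquad X=\colim_sX_s,$$
where the colimit is taken along the inclusions $\iota$. We have equivariant inclusions $\iota_s:X_s\to X$ and retractions $r_s:X\to X_s$, whose connectivities tend to infinity. So $X$ is simply connected and of finite type, $X\simeq\lim_sX_s$ along the retractions, and $Z\simeq X_0\to X$ is $N$-connected.

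For a self-map $\theta$ of $X$ put $\theta_s=r_s\theta\iota_s$. Our aim is to show that $\theta_{s+1}$ is good whenever $\theta$ is an equivalence. We do this by recognising the labels in the ring $H=H^*(X;\FF)$, where $\FF$ is a prime field. All classes and ideals below are homogeneous.

For $p\in P_s$ define the {\it piece}
$$W_p=T_p\times K_{\ge p^-}=T_p\times K_{\ge p}\times K_{p^-}\ \longrightarrow\ X_{s+1}\ \longrightarrow\ X.$$
For $a\in P_s^+$, the map $T_a\times K_{\ge a}\to X_{s+1}$ factors up to homotopy through $W_{\rho(a)}$. If $p\in P_t$, then the retraction $r_t$ restricted to $W_p$ factors through $T_p$. By (P3) we obtain:
\begin{equation}\label{later}
\mbox{if $p\in P_t$ and $t>s$, then $W_p\to X\to X_{s+1}$ is null-homotopic.}
\end{equation}

Each component $c$ of a piece is equivalent to a connected loop space of finite type. By Borel's structure theorem for Hopf algebras \cite{Bor}, its cohomology modulo nilpotents is a polynomial ring. Hence
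$$\pp_c=\{x\in H:\ x|_c\mbox{ is nilpotent}\}$$
is a prime ideal. Let $\qq_p$ be the intersection of the ideals $\pp_c$ over the finitely many components of $W_p$.

\begin{lem}\label{primes}
\begin{itemize}
\item[(i)] A class of positive degree on $X_s$ is nilpotent if it is nilpotent on $W_p$ for all $p\in P_t$ with $t<s$. A class in $H$ is nilpotent if it lies in every $\pp_c$.
\item[(ii)] For each component $c$ of $W_p$ there is a class $y_c\in H$ of degree $2n(p^-)$ which lies in $\pp_{c'}$ for all $c'\ne c$, but not in $\pp_c$.
\item[(iii)] The lowest positive degree in which $H/\pp_c$ is nonzero is $2n(p^-)$.
\end{itemize}
\end{lem}

\Proof (i) The first assertion holds for $s=0$ because $Z$ is a finite complex. The inductive step is Lemma \ref{nil} with $D=\emptyset$. The second assertion follows, since every class on $X$ is pulled back from $X_s$ for all large $s$.

(ii) Let $p\in P_s$. By (\ref{cover}), $X_{s+1}$ is the union of $W_p$ and the subspace $C$ on which the coordinate $x_{p^-}$ equals $*$. Their intersection is $T_p\times K_{\ge p}$. Consider the class on $W_p$ which is the lowest fundamental class of $K_{p^-}$ on $c$ and zero on the other components. It vanishes on the intersection, so it extends to a class on $X_{s+1}$ which vanishes on $C$. Let $y_c$ be the pullback of this class to $X$. It is not nilpotent on $c$. It vanishes on the other pieces of stage at most $s$, because they map into $C$. It vanishes on the later pieces by (\ref{later}).

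(iii) By (P3), a class of positive degree on $X$ vanishes on $T_p\times\{*\}\subset W_p$. Since $K_{\ge p^-}$ is $(2n(p^-)-1)$-connected, a class of positive degree less than $2n(p^-)$ vanishes on all of $W_p$. The class $y_c$ attains the bound. \Qed

\begin{lem}\label{invariant}
Every automorphism $\alpha$ of the graded ring $H$ preserves each ideal $\qq_p$.
\end{lem}

\Proof By (i) and (ii) of Lemma \ref{primes}, $y_c\pp_c$ consists of nilpotent elements for every $c$. Fix a component $c$ of $W_p$, and put $\pp=\alpha(\pp_c)$ and $y=\alpha(y_c)$. The class $y$ is not nilpotent, so $y\notin\pp_{c'}$ for some $c'$. As $y\pp$ consists of nilpotent elements, $\pp\subset\pp_{c'}$. In particular $y_{c'}\notin\pp$. As $y_{c'}\pp_{c'}$ consists of nilpotent elements, $\pp_{c'}\subset\pp$. Thus $\alpha(\pp_c)=\pp_{c'}$.

The numbers $n(p^-)$ are all distinct, so (iii) shows that $c'$ is a component of the same piece $W_p$. The same holds for $\alpha^{-1}$. Hence $\alpha$ permutes the primes belonging to $W_p$. \Qed

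\begin{pro}\label{good}
If $\theta$ is a self-equivalence of $X$, then $\theta_{s+1}$ is a good self-map of $X_{s+1}$ for every $s\ge0$.
\end{pro}

\Proof Fix $q\in P_s$ and $t\in T_q$. We apply Lemma \ref{lifting} to the maps $U_q\to X_{s+1}$ and $\theta_{s+1}j_{q,t}$. Fix also $\FF$ and $m\ge n(q)$, and put
$$e=r_{s+1}^*e_{q,m},\qquad x=(\theta^*)^{-1}e,\qquad\bar x=\iota_{s+1}^*x.$$

The class $e$ vanishes on $W_p$ unless $p\in P_s$ and $p\le q$. For pieces of stage at most $s$ this is clear from the construction, and for later pieces it follows from (\ref{later}). By Lemma \ref{invariant}, $x\in\qq_p$ for all $p$ with the same exceptions. So $\bar x$ is nilpotent on $X_s$ by Lemma \ref{primes}(i). It is also nilpotent on $T_a\times K_{\ge a}$ for every $a\in P_s^+$ with $a\not\le q$. By Lemma \ref{nil}, a power of $\bar x$ annihilates $H^*(X_{s+1},U_q)$. This is condition (a).

The class $r_{s+1}^*\bar x-x$ vanishes on $X_{s+1}$, so it lies in $\qq_q$. Applying $\theta^*$ and Lemma \ref{invariant}, we get $\theta^*r_{s+1}^*\bar x-e\in\qq_q$. Since $j_{q,t}$ factors through $W_q$, the class $(\theta_{s+1}j_{q,t})^*\bar x-e_m$ is nilpotent. This is condition (b). \Qed

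\section{Loop spaces as centres}\label{realisation}

\begin{theorem}\label{main}
Let $Y$ be a connected space with finite fundamental group and finitely generated homotopy groups. Let $Z$ be a simply connected finite complex and let $N\ge2$. Then there are a simply connected space $X$ of finite type and an $N$-connected map $Z\to X$ such that
$$\B\!\Aut(X)\simeq Y.$$
\end{theorem}

\Proof Let $X$ be the space of Section \ref{iteration}. The action of $G=\Omega Y$ is a map of $\infty$-groups $G\to\Aut(X)$. We show that it is an equivalence.

Since $X$ is both the colimit and the limit of the spaces $X_s$, we have
$$\Map(X,X)\simeq\lim_s\Map(X_s,X_s),$$
with transition maps $\phi\mapsto r\phi\iota$ and projections $\theta\mapsto\theta_s$. Let $M_s\subset\Map(X_s,X_s)$ be the union of the components which contain $\theta_s$ for some $\theta\in\Aut(X)$. Then $\lim_sM_s$ is a union of components of $\Map(X,X)$ containing $\Aut(X)$. A map in $\lim_sM_s$ induces isomorphisms on homotopy groups in every finite range, because the connectivities of $\iota_s$ and $r_s$ tend to infinity. So $\lim_sM_s=\Aut(X)$.

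By Proposition \ref{good}, $M_{s+1}$ consists of good maps. Proposition \ref{rigid} therefore gives a tower
$$M_0\longleftarrow G\stackrel{c}{\longleftarrow}M_1\longleftarrow G\stackrel{c}{\longleftarrow}M_2\longleftarrow\cdots$$
in which the unmarked arrows are the action maps. The composites $M_{s+1}\to M_s$ are homotopic to the transition maps, so the limit of this tower is $\Aut(X)$. The composites $G\to G$ are homotopic to the identity, so the projection $\Aut(X)\to M_1\to G$ is an equivalence. Its composite with $G\to\Aut(X)$ is homotopic to the identity. Hence $G\to\Aut(X)$ is an equivalence. \Qed

\Example The spaces $S^4$ and $\mathbb{C}P^2$ are classifying spaces of simply connected spaces of finite type, with no localisation. Taking $Y$ to be a point, we see that every simply connected finite complex has an $N$-connected map to a space whose space of self-equivalences is contractible.

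\begin{theorem}\label{loops}
Let $k\ge1$, and let $B$ be a grouplike $E_{k+1}$-space with finitely generated homotopy groups, including $\pi_0$. Then $B$ is equivalent, as an $E_{k+1}$-space, to the centre of a grouplike $E_k$-space $A$ with finitely generated homotopy groups. Moreover, $A$ can be as highly connected as we wish.
\end{theorem}

\Proof Write $B=\Omega^{k+1}Y$ with $Y$ $k$-connected. Apply Theorem \ref{main} with $Z$ a point and any $N>k$. Then $X$ is $N$-connected. Put $A=\Omega^kX$ and use (\ref{loopcentre}). \Qed

\section{Example: a monoid which is not a centre}\label{rotations}

We now show that Theorem \ref{loops} needs the assumption that $B$ is grouplike. The group $O(k)$ acts on the operad $E_k$, and hence by symmetric monoidal equivalences on $\A_k(\V)$. Dunn's equivalence is induced by the product of embeddings. So the induced action on $\A_{k+1}(\V)$ is the restriction of the standard action of $O(k+1)$. On the space $E_{k+1}(2)\simeq S^k$ of binary operations this is the linear action.

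\begin{lem}\label{Jhom}
For every $k\ge3$ there are $j\ge k+1$ and $\gamma\in\pi_jO(k)$ with nonzero image in $\pi_j(\Map(S^k,S^k),{\rm id})$.
\end{lem}

\Proof Unreduced suspension gives a map $\Map(S^k,S^k)\to\Omega^{k+1}S^{k+1}$. So it is enough to find $\gamma$ such that the class $J(\gamma)\in\pi_{j+k}S^k$ has nonzero suspension. We use the notation and computations of \cite{Toda}.

For $k=3$, compose a generator of $\pi_3SO(3)$ with $\eta$. Then $j=4$ and $J(\gamma)=\nu'\eta_6\ne0$, and suspension is injective on the homotopy groups of $S^3$.

For $k=4$, compose the map $S^3\to SO(4)$ given by quaternion multiplication with $\eta^2$. Then $j=5$, and the suspension of $J(\gamma)$ is $\nu_5\eta_8^2\ne0$.

For $k\ge5$, put $i=\lfloor(k-1)/2\rfloor$ and $j=4i-1$, so that $j\ge k+1$. After inverting $2$, the space $SO/SO(2i+1)$ is $(4i+2)$-connected. Hence $\pi_jSO(k)\to\pi_jSO$ is surjective after inverting $2$. The image of the stable $J$-homomorphism in degree $4i-1$ has order divisible by $3$ \cite{Ad}. So some $J(\gamma)$ is stably nonzero. \Qed

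\begin{theorem}\label{monoid}
For every $k\ge3$ there is an $E_{k+1}$-space of finite type which is not equivalent to the centre of any $E_k$-space.
\end{theorem}

\Proof Choose $j$ and $\gamma$ as in Lemma \ref{Jhom}. By Theorem \ref{main} there are a connected space $M$ with $\Aut(M)$ contractible and a $(j+k+2)$-connected map $f:S^k\to M$.

We use the Fulton-MacPherson model of $E_{k+1}$ with its action of $O(k+1)$ \cite{Sal}. It has one operation in each of the arities $0$ and $1$, and its space of binary operations is $S^k$. We let it act on
$$B=\{1,x,y,0\}\sqcup M$$
as follows. Given an operation and a list of inputs, first delete all the inputs equal to $1$ by means of the nullary operation. If no input remains, the result is $1$. If one input remains, the result is that input. If exactly $x$ and $y$ remain, the result is $f(\omega)$, where $\omega\in S^k$ is the remaining operation with $x$ placed first. In all other cases the result is $0$. This rule is continuous and compatible with composition of operations.

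The space $B^\times$ is a point. If $B$ were a centre, Proposition \ref{obstruction} would show that $\gamma$ has zero image in $\pi_j(\M_{k+1},B)$.

Consider, however, a family of $E_{k+1}$-spaces over a simply connected base, with fibre $B$ at the base point. The components containing $x$ and $y$ are contractible. The components of type $M$ form a canonically trivial fibration, since $\Aut(M)$ is contractible. So the binary operations on $(x,y)$ define a map from the base to $\Map(S^k,M)$. This gives a homomorphism
$$\pi_j(\M_{k+1},B)\longrightarrow\pi_j(\Map(S^k,M),f)\cong\pi_j(\Map(S^k,S^k),{\rm id}).$$
Up to sign, it sends the image of $\gamma$ to the nonzero class of Lemma \ref{Jhom}. Thus $B$ is not a centre. \Qed

\Remark The same proof applies when $\V$ is the $\infty$-category of $(\infty,n)$-categories. So $B$ is not the centre, in the sense of Baez and Dolan, of any $k$-tuply monoidal $(\infty,n)$-category.

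\section{Rescaling of Hochschild complexes}\label{rescaling}

Let $\FF$ be a field of characteristic zero and let $k\ge2$. Complexes are graded cohomologically. The homology $\Pois_k$ of $E_k$ is the operad of graded commutative algebras with a Poisson bracket of degree $1-k$.

We use the formality of $E_k$ as a Hopf operad \cite{K,Fr,FW} in the following form; compare the introduction to \cite{Saf}. For a connective commutative $\FF$-algebra $R$, the symmetric monoidal $\infty$-category $\A_k(\Mod_R)$ is equivalent to that of differential graded $\Pois_k$-algebras over $R$. The equivalence is natural in $R$, commutes with the symmetric monoidal forgetful functors to $\Mod_R$, and identifies the Browder bracket on cohomology with the Poisson bracket.

The number of brackets is a grading of $\Pois_k$ compatible with its composition and its Hopf structure. So the multiplicative group acts on this Hopf operad. We obtain a pointed map $\lambda\mapsto\sigma_\lambda$ from the space $\Gm(R)$ of units of $R$ to the space of symmetric monoidal self-equivalences of $\A_k(\Mod_R)$ over $\Mod_R$. This map is natural in $R$. If $R$ is discrete, $\sigma_\lambda$ keeps the product and multiplies the bracket by $\lambda$. As in Section \ref{general}, $\sigma_\lambda$ also acts on $E_{k+1}$-algebras.

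\begin{lem}\label{bracket}
Let $R$ be discrete and let $C$ be an $E_{k+1}$-algebra over $R$. Then $\sigma_\lambda C$ has the same underlying associative algebra as $C$, and its Browder bracket is $\lambda$ times that of $C$.
\end{lem}

\Proof The first statement holds because $\sigma_\lambda$ commutes with the symmetric monoidal forgetful functor. For the second, we may assume by naturality that $C$ is free on two classes $x$ and $y$. The part of $H^*C$ bilinear in $x$ and $y$ has basis $xy$, $\{x,y\}$. So the new bracket of $x$ and $y$ is $\mu\{x,y\}$ for some $\mu\in R$.

The bar construction $R\otimes_CR$ of an augmented $E_{k+1}$-algebra is an $E_k$-algebra. The homology suspension $\rm s$, from the cohomology of the augmentation ideal to that of the bar construction, depends only on the augmented associative algebra. For our free algebra the bar construction is free on ${\rm s}x$ and ${\rm s}y$. In the bilinear part of the bar complex, the classes $x|y$ and $y|x$ can hit only the product $xy$. Hence ${\rm s}\{x,y\}=u\{{\rm s}x,{\rm s}y\}$ for a unit $u$. By naturality this identity holds in every augmented $E_{k+1}$-algebra, for classes of the same degrees.

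Apply it to $\sigma_\lambda C$, whose bar construction is $\sigma_\lambda(R\otimes_CR)$. We get $\mu u\{{\rm s}x,{\rm s}y\}=u\lambda\{{\rm s}x,{\rm s}y\}$, so $\mu=\lambda$. \Qed

Write $B[\varepsilon]=B\otimes\FF[\varepsilon]/(\varepsilon^2)$.

\begin{pro}\label{exact}
Suppose that $B$ is the centre of an $E_k$-algebra $A$ over $\FF$, that $H^0B=\FF$, and that $H^{k+1}B=0$. Then there is an equivalence of $E_{k+1}$-algebras
$$\sigma_{1+\varepsilon}(B[\varepsilon])\longrightarrow B[\varepsilon]$$
over $\FF[\varepsilon]/(\varepsilon^2)$ which is the identity modulo $\varepsilon$.
\end{pro}

\Proof For an augmented algebra $R$, let $\Def(R)$ be the fibre of
\begin{equation}\label{deffib}
\M_{k+1}(\Mod_R)\longrightarrow\M_{k+1}(\Mod_\FF)
\end{equation}
over $B$, and let $\hat\Gm(R)$ be the fibre of $\Gm(R)\to\Gm(\FF)$ over $1$. The orbit maps $\hat\Gm(R)\to\Def(R)$ are natural in $R$.

Let $R_i=\FF\oplus\FF[i]$ be the trivial square-zero extension by a class of degree $-i$. Then $R_0=\FF[\varepsilon]/(\varepsilon^2)$ and $R_i\simeq\FF\times_{R_{i+1}}\FF$. Tensoring with a module preserves this pullback. So the symmetric monoidal functor
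$$\Mod_{R_i}\longrightarrow\Mod_\FF\times_{\Mod_{R_{i+1}}}\Mod_\FF$$
is fully faithful, and $\Def(R_i)\to\Omega\Def(R_{i+1})$ is an inclusion of components. Put $R=R_{k+1}$. It follows that $\pi_0\Def(R_0)$ injects into $\pi_{k+1}\Def(R)$. The map (\ref{deffib}) has a section, so $\pi_{k+1}\Def(R)$ injects in turn into $\pi_{k+1}(\M_{k+1}(\Mod_R),B\otimes R)$. By naturality of the orbit maps, it is enough to show that
$$\pi_{k+1}\Gm(R)\longrightarrow\pi_{k+1}(\M_{k+1}(\Mod_R),B\otimes R)$$
is zero.

Since $R$ is finite-dimensional over $\FF$, the Hochschild complex commutes with base change to $R$. Thus $B\otimes R$ is the centre of $A\otimes R$ in $\Mod_R$. We have
$$H^0(B\otimes R)=H^0B\oplus H^{k+1}B=\FF.$$
This field injects into $H^0(A\otimes R)$, because $A\ne0$. Now apply Proposition \ref{obstruction} with $j=k+1$. \Qed

\Remark This proposition was suggested by the description of the centre of a Poisson algebra by polyvector fields \cite{CW}, where the Euler derivation rescales the Schouten bracket. We do not use that description. A graded Poisson algebra with zero differential always satisfies the conclusion, since multiplication by the degree rescales its bracket. So a counterexample has to involve a Massey product. The way we use it to exclude all gradings is modelled on the rigid Sullivan algebras of Arkowitz and Lupton \cite{AL}.

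\begin{theorem}\label{linear}
For every $k\ge2$ and every field $\FF$ of characteristic zero there is a finite-dimensional $E_{k+1}$-algebra over $\FF$ which is not equivalent to the Hochschild complex of any $E_k$-algebra.
\end{theorem}

\Proof Fix an odd integer $L>k+30$. Let $B_0$ be the free graded commutative algebra on the following generators:
$$\begin{array}{c|ccccccccc}
&p_1&t&p_2&u&p_3&a&b&\xi&v\\ \hline
\mbox{degree}-L&0&1&2&3&4&10&20&L+29&L+4-k
\end{array}$$
So $t$ and $u$ are even, while $p_1,p_2,p_3,a,b,\xi$ are odd. Put
$$d\xi=ab,\qquad\{t,u\}=v,$$
and let the other differentials of generators, and the brackets of the other pairs of generators, be zero. This makes $B_0$ a differential graded $\Pois_{k+1}$-algebra.

Call a monomial {\it special} if it is a monomial in $p_1,p_2,p_3,t,u,v$ multiplied by one of $1,a,b,a\xi$. Special monomials are cocycles, and they are linearly independent in cohomology. Let $N$ be a large even integer. Choose a linear functional on $B_0^N$ which vanishes on coboundaries and equals $1$ on all special monomials of degree $N$. Let $B$ be the quotient of $B_0$ by the kernel of this functional and by all elements of degree greater than $N$. Every element of positive degree has degree greater than $k$, so we have divided by a differential Poisson ideal. The algebra $B$ is finite-dimensional. It has the same cohomology as $B_0$ in degrees at most $N-2$, and $H^NB=\FF$. In particular $H^0B=\FF$ and $H^{k+1}B=0$.

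Regard $B$ as an $E_{k+1}$-algebra by formality. Its Browder bracket is the given one. Its underlying $A_\infty$-algebra has the given product as $m_2$, and $m_3=0$ because $\Pois_{k+1}$ has no operations of degree $-1$. So triple Massey products can be computed in the commutative algebra $B$.

Two facts follow from the table of degrees. First, each of $p_1,p_2,p_3,t,u,a,b$ spans the cohomology in its degree. Second, the cohomology vanishes in degrees $2|a|-1=2L+19$ and $|a|+|b|-1=2L+29$. So the Massey product
$$\langle a,a,b\rangle=\pm\,a\xi$$
has no indeterminacy.

Suppose that $B$ is a centre. The equivalence of Proposition \ref{exact} acts on cohomology as $1+\varepsilon D$ for a linear map $D$ of degree zero. By Lemma \ref{bracket} it preserves products and Massey products, and it carries $(1+\varepsilon)\{x,y\}$ to the bracket of the images of $x$ and $y$. Hence $D$ is a derivation of the product, and
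$$D\{x,y\}=\{Dx,y\}+\{x,Dy\}-\{x,y\}.$$
The classes $p_1,p_2,p_3,t,u,a,b$ are eigenvectors of $D$. Denoting eigenvalues by $w$, we find that $a\xi$ and $v$ are eigenvectors too, with
\begin{equation}\label{weights}
w(a\xi)=2w(a)+w(b),\qquad w(v)=w(t)+w(u)-1.
\end{equation}

All special monomials of degree $N$ represent the same nonzero class, so they have the same eigenvalue. The greatest common divisor of $|t|$ and $|u|$ is $2$, and $N$ is large. So there are two different monomials $t^iu^j$ of degree $N$. Comparing them gives $w(t)=\kappa|t|$ and $w(u)=\kappa|u|$ for some $\kappa\in\FF$, and the eigenvalue in degree $N$ is $\kappa N$.

For large $N$, each of the finitely many even special monomials $h$ used below can be multiplied by some $t^iu^j$ into degree $N$. This gives $w(h)=\kappa|h|$. Taking $h=p_1p_2$, $p_1p_3$ and $p_2p_3$, we get $w(p_1)=\kappa|p_1|$. Then, using $h$ or $hp_1$ according to parity, we get $w(h)=\kappa|h|$ for $h=a$, $b$, $a\xi$ and $v$.

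Since $|a\xi|=2|a|+|b|-1$, the first equation in (\ref{weights}) forces $\kappa=0$. The second equation then reads $0=-1$. This contradiction shows that $B$ is not a centre. \Qed

\end{document}
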